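# Random Lipschitz functions and convex gradient surfaces fluctuate like the free field

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a uniformly random real-valued Lipschitz function on $\mathbb Z^d$ is localised for every $d\ge3$. More generally, for every even convex potential and every bounded-degree graph, the covariance of the gradient surface is comparable to the Green function. This settles the Brascamp–Lieb–Lebowitz conjecture for all convex potentials. For potentials of at least quadratic growth, including the Lipschitz constraint, we prove a dimension-free logarithmic Sobolev inequality. It follows that a random Lipschitz function has maximum of order $(\log L)^{1/d}$ in a box of side $L$ when $d\geq 3$, and range of order $\log\log n$ on every bounded-degree expander with $n$ vertices.

## 1. The problem and the results

Let $G=(V,E)$ be a finite connected loopless multigraph with a root $o$. Assume every vertex other than $o$ has degree at most $\Delta$, where $\Delta\ge2$. Zero boundary conditions on a set of vertices are obtained by merging that set into the root.

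Let $X=\{\varphi\in\mathbb R^V:\varphi(o)=0\}$. Orient the edges and write $\varphi_e=\varphi(x)-\varphi(y)$ for $e=(x,y)$. Give $X$ the Dirichlet inner product
$$\langle\varphi,\psi\rangle=\sum_e\varphi_e\psi_e .$$
All norms, gradients $\nabla$ and divergences on $X$ refer to this inner product.

A *convex potential* is an even convex function $U:\mathbb R\to[0,\infty]$ with $U(0)=0$ that is finite near $0$ and not identically zero. Its scale is $s_U=\sup\{t:U(t)\le1\}$. The associated random surface has law
$$d\mu\propto \exp(-W(\varphi))\,d\varphi,\qquad W(\varphi)=\sum_eU(\varphi_e).$$
The *hammock potential* is $0$ on $[-1,1]$ and $\infty$ elsewhere. For it, $\mu$ is uniform on the polytope of real 1-Lipschitz functions vanishing at $o$.

### Previous work

Brascamp, Lieb and Lebowitz [4] conjectured in 1975 that, for general potentials on $\mathbb Z^d$, the height variance stays bounded when $d\ge3$ and diverges when $d=2$. They proved the upper bound for uniformly convex potentials and some others of quadratic growth. The strongest later upper bounds relevant here are the following.

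- Magazinov and Peled [12] treat convex $U$ with $U''>0$ almost everywhere, on tori.
- Dario [8] treats convex $C^2$ potentials with $U''(t)\asymp|t|^{p-2}$ at infinity, $p>2$, on tori.
- Sellke [20] treats possibly nonconvex potentials with $U'(t)\ge\min(\varepsilon t,(1+\varepsilon)/t)$ for $t>0$, on transient graphs.
- Buchholz, Cotar and Schweiger [5] prove Brascamp–Lieb and Poincaré inequalities for potentials with $U'(t)\ge\alpha t$ for $t>0$.

None of these covers the hammock potential. For that model, Miłoś and Peled [13] proved delocalisation in two dimensions (see also [6]), and a recent preprint [14] obtains a free field limit on the planar triangular lattice. I know of no previous proof of localisation in any dimension $d\ge3$.

Peled, Samotij and Yehudayoff [17] asked whether real Lipschitz functions on expanders are flat. Their theorem, and its improvement by Krueger, Li and Park [11], concern integer-valued $M$-Lipschitz functions with $M$ bounded in terms of the degree. Park's survey [16] describes the real-valued question as wide open.

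### New results

**Theorem 1.** There is $C=C(\Delta)$ such that, for every convex potential and every $\psi\in X$,
$$C^{-1}s_U^2\|\psi\|^2\le \operatorname{Var}_\mu\langle\psi,\varphi\rangle\le Cs_U^2\|\psi\|^2 .$$

Let $\mathsf G$ be the inverse of the graph Laplacian on $V\setminus\{o\}$. The functional $\sum_v\eta(v)\varphi(v)$ has squared norm $\eta^{T}\mathsf G\eta$. So Theorem 1 says that $\operatorname{Cov}(\varphi)\asymp s_U^2\mathsf G$ as quadratic forms. In particular, $\operatorname{Var}\varphi(v)\asymp s_U^2R_{\rm eff}(v,o)$.

**Theorem 2.** Suppose also that $U(t)\ge at^2-b$ for some $a,b>0$, as holds for the hammock potential. There is $C=C(U,\Delta)$ such that
$$\operatorname{Ent}_\mu(g^2)\le C\,\mathbb E_\mu\|\nabla g\|^2$$
for all bounded smooth $g$ with bounded gradient. Consequently
$$\mu\big(|\langle\psi,\varphi\rangle|\ge t\big)\le2\exp\big(-t^2/(C\|\psi\|^2)\big).\tag{1}$$

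Here $\operatorname{Ent}(F)=\mathbb E F\log F-\mathbb EF\log\mathbb EF$. The growth assumption is necessary already for a single edge.

**Corollary 3.** For every convex potential, the zero-boundary surfaces along an exhaustion of an infinite connected bounded-degree graph have bounded variance at a fixed vertex if and only if the graph is transient. In $[-L,L]^d$, the variance at the origin is of order $\log L$ for $d=2$ and of order $1$ for $d\ge3$.

**Corollary 4.** Let $\varphi$ be a uniformly random real Lipschitz function.

(a) Let $d\ge3$, with $\varphi=0$ outside $[-L,L]^d$. Then $\mathbb P(|\varphi(v)|\ge t)\le2\exp(-c_dt^d)$ for $t\ge1$. With probability tending to one, $\max|\varphi|\asymp_d(\log L)^{1/d}$.

(b) Let $G$ have $n$ vertices, maximum degree at most $\Delta$, and Laplacian spectral gap at least $\gamma>0$. With probability tending to one as $n\to\infty$, $\max\varphi-\min\varphi\asymp_{\Delta,\gamma}\log\log n$.

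The upper bound in Theorem 1 uses the recently proved Kannan–Lovász–Simonovits (KLS) conjecture [1,3]. Theorem 2 and the lower bound do not, so **all the conclusions about Lipschitz functions are independent of KLS**. Nonconvex potentials and growing degrees are not treated.

### Method

Two steps of the proof parallel the idea of Falgas-Ravry, Hancock, Strömberg and Uzzell [9] for bodies defined by local constraints: estimate volume through the entropy of inscribed boxes, and discretise the coordinates to cover the body by a few boxes, called containers. Their theorem concerns dense constraint systems and does not apply here. We prove local versions of both steps directly, borrowing their container formulation for the second.

Inscribed boxes show that nearly saturated edges are rare (Section 2). Near a given edge, most of the measure is therefore covered by a bounded number of boxes. Each box can be slid until that edge feels the curvature of $U$ (Section 3). The uncovered mass costs only a small multiple of the constant being estimated, and can be absorbed (Sections 4 and 5).

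### Normalisation

It suffices to treat smooth finite $U$ with $U(1)=1$, provided constants depend only on $\Delta$, and on $a,b$ in Theorem 2.

Indeed, take the envelopes $\inf_s\{U(s)+j(t-s)^2\}$, mollify them evenly at sufficiently small scales, and subtract the value at $0$. The resulting potentials converge to $U$ almost everywhere, and their scales converge to $s_U$. They have a common lower bound growing linearly, and a common quadratic one if $U$ has one. Rescaling and dominated convergence transfer the inequalities.

In Sections 2–6 we assume this normalisation. Convexity gives $U(t)\le t$ on $[0,1]$, and $U(t)\ge t$, $U'(t)\ge1$ on $[1,\infty)$.

## 2. Inscribed boxes

For $0<\varepsilon<1$ define $\ell(\varepsilon)\in[1,1/\varepsilon]$ by $U(\ell(\varepsilon))=1/\varepsilon$. Call an edge $e$ *$\varepsilon$-tight* if $|\varphi_e|>\ell(\varepsilon)-\varepsilon$.

Let $\pi$ be the probability measure on $(0,\infty)$ with $\pi([t,\infty))=\exp(-U(t))$. Give $(\varphi,r)$ the joint law proportional to
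$$d\varphi\prod_e\mathbf 1\{|\varphi_e|\le r_e\}\,\pi(dr_e).$$
Then $\varphi$ has law $\mu$. Given $r$, it is uniform on the symmetric polytope $P_r=\{\varphi:|\varphi_e|\le r_e\ \forall e\}$.

**Lemma 5.** There is a function $q$, depending only on $\Delta$, with $q(\varepsilon)\to0$ as $\varepsilon\to0$, such that for every $A\subseteq E$:

(a) $\mathbb P(e\text{ is $\varepsilon_e$-tight for all }e\in A)\le\prod_{e\in A}q(\varepsilon_e)$.

(b) $\mathbb P(r_e-|\varphi_e|<\varepsilon\text{ for all }e\in A)\le q(\varepsilon)^{|A|}$.

(c) If $U(t)\ge at^2-b$, then $\mathbb E\exp(c\sum_{e\in A}\varphi_e^2)\le C^{|A|}$, where $c,C>0$ depend only on $\Delta,a,b$.

For the hammock potential, an estimate of this kind was proved by a different method in [6].

*Proof.* Assign each edge a non-root endpoint. Properly colour $G-o$ with $\Delta+1$ colours. Classify each edge by the colour of its assigned endpoint and its index among the edges at that endpoint. This gives $D=\Delta(\Delta+1)$ classes. Within a class, the assigned endpoints are distinct and nonadjacent.

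First let $A$ consist of $k$ edges of one class, with assigned endpoints $V_A$. Let $p$ be the density of $Y=(\varphi_e)_{e\in A}$. We claim that $p(0)\le C_0^k$, where $C_0=C_0(\Delta)$.

Given $r$ and the heights outside $V_A$, the heights on $V_A$ are uniform on a box $\prod_{v\in V_A}J_v$. Up to signs, $Y$ is a translate of these heights. Since conditioning reduces differential entropy,
$$h(Y)\ge\sum_{v\in V_A}\mathbb E\log|J_v| .$$
The side lengths are
$$|J_v|=\min_{e=uv,\ e'=u'v}\big(r_e+r_{e'}-|\varphi(u)-\varphi(u')|\big).$$

Given $r$, the variable $\varphi(u)-\varphi(u')$ is either zero or has an even log-concave density supported in $[-r_e-r_{e'},r_e+r_{e'}]$. So, for $0<t<1$, its absolute value exceeds $(1-t)(r_e+r_{e'})$ with probability at most $t$.

The law of $r_e$ is $\pi$ reweighted by a nondecreasing function, because $\operatorname{vol}P_r$ increases with $r_e$. Hence $\mathbb P(r_e<t)\le1-\exp(-U(t))\le t$. Together these bounds give
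$$\mathbb P(|J_v|<t^2)\le(\Delta^2+\Delta)t .$$
Thus $h(Y)\ge-C(\Delta)k$.

By Prékopa's theorem $p$ is log-concave, so $p(y/2)\ge\sqrt{p(0)p(y)}$. Integrating this and using Jensen's inequality,
$$h(Y)\le2\log\int\sqrt p\le\log\big(4^k/p(0)\big).$$
This proves the claim.

The function $p(y)\exp(\sum_{e\in A} U(y_e))$ is also even and log-concave by Prékopa's theorem, so it is largest at $0$. Given $\varphi$, the $r_e$ are independent, with law $\pi$ conditioned on $r_e\ge|\varphi_e|$. The law of $(\varphi_e,r_e)_{e\in A}$ is therefore bounded above by
$$\prod_{e\in A}C_0\mathbf 1\{|y_e|\le r_e\}\,dy_e\,\pi(dr_e).$$

For arbitrary $A$ and functions $g_e\ge0$, Hölder's inequality over the classes now gives
$$\mathbb E\prod_{e\in A}g_e(\varphi_e,r_e)\le\prod_{e\in A}\Big(C_0\iint_{|t|\le r}g_e(t,r)^D\,dt\,\pi(dr)\Big)^{1/D}.$$
For (a), the double integral is at most $2\varepsilon_e+2\exp(-1/\varepsilon_e)\le4\varepsilon_e$. For (b), it is at most $2\varepsilon$. Take $q(\varepsilon)=(4C_0\varepsilon)^{1/D}$. For (c), take $c=a/(2D)$. ∎

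## 3. Local containers

From now on, a *box* is a subset of $X$ obtained by restricting some of the increments $\varphi_e$ to intervals.

**Lemma 6.** For every $\delta\in(0,1)$ there is $M=M(\Delta,\delta)\ge1$ with the following property. Each edge $e$ has an edge set $N(e)\ni e$ and a family $\mathcal C_e$ of at most $M$ boxes such that:

(i) Each $N(e)$ meets $N(e')$ for at most $M$ edges $e'$.

(ii) Let $\mathcal B_e=X\setminus\bigcup\mathcal C_e$. If $N(e_1),\dots,N(e_k)$ are pairwise disjoint, then $\mu(\bigcap_i\mathcal B_{e_i})\le\delta^k$.

(iii) Each box in $\mathcal C_e$ has a vector $\psi\in X$, with $\|\psi\|\le M$ and $\psi_{e'}=0$ outside $N(e)$, and a measurable function $\tau$ with values in $(0,1]$. For every $\varphi$ in the box,
$$W(\varphi+t\psi)\le W(\varphi)+\log M\quad(0\le t\le\tau(\varphi)),$$
$$\int_0^{\tau(\varphi)}U''(\varphi_e+t\psi_e)\,dt\ge1/M .$$

*Proof.* **Good configurations.** Choose $\varepsilon$ with $q(\varepsilon)\le\min\{\delta/3,(4\Delta)^{-2}\}$. Choose an even $R\ge8/\varepsilon^2$ with $2^{1-R}\le\delta/3$.

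Write $e=(x,y)$. Let $B$ consist of the vertices within distance $R$, in $G-o$, of a non-root endpoint of $e$. Let $N(e)$ be the set of edges meeting $B$. Its size, and the overlap count in (i), are bounded in terms of $\Delta$ and $R$. Choose $\eta\le\varepsilon/2$, depending only on $\Delta$ and $\delta$, with $|N(e)|q(\eta)\le\delta/3$.

Call $\varphi$ *good* if the following hold.

1. The edge $e$ is not $\varepsilon$-tight.
2. Every self-avoiding path of $R$ edges in $G-o$ starting at an endpoint of $e$ has at least $R/2$ edges that are not $\varepsilon$-tight.
3. No edge of $N(e)$ is $\eta$-tight.

Any failure is witnessed by a set of tight edges in $N(e)$. The sum of the bounds of Lemma 5(a) over all witnesses is at most
$$q(\varepsilon)+2\Delta^R2^Rq(\varepsilon)^{R/2}+|N(e)|q(\eta)\le\delta .$$
For disjoint neighbourhoods these bounds multiply. Thus (ii) holds once our boxes cover all good configurations.

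**A target configuration.** Put $\ell=\ell(\eta)$ and $\lambda=\ell-\eta\ge1/2$. Let $\varphi$ be good, with $\varphi_e\ge0$. The case $\varphi_e<0$ is symmetric. Let $\Gamma$ be the graph formed by $N(e)$ after deleting $e$ and all edges parallel to it. We construct $z\in X$ such that
$$z=\varphi\text{ off }B,\qquad z_e=-1,\qquad |z_{e'}|\le\lambda\text{ for all edges $e'$ of }\Gamma .$$

If $e$ contains the root, the condition $z_e=-1$ determines $z(x)$ and $z(y)$. Otherwise, let $a_0$ be the point nearest $0$ in the closed interval between $\varphi(x)$ and $\varphi(y)$. Among unit intervals containing $a_0$, take the one whose midpoint is nearest $0$. Use its endpoints as $z(x)<z(y)$. Then
$$|z(v)|\le\max\{1/2,|\varphi(v)|\}\qquad(v=x,y).\tag{2}$$
In both cases, $|z(v)-\varphi(v)|\le1+|\varphi_e|\le2/\varepsilon$ for $v=x,y$.

The values of $z$ are now prescribed at $x$, at $y$, and off $B$. By the McShane extension theorem, it suffices to check the following: along every self-avoiding path of length $k$ in $\Gamma$ with prescribed ends and no prescribed interior vertex, the end values differ by at most $\lambda k$. There are four cases.

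- Both ends are outside $B$. Use condition 3.
- The ends are $x$ and $y$. Then $k\ge2$, and the difference is $1\le\lambda k$.
- One end is $x$ or $y$, and the other is $o\notin\{x,y\}$. Use (2) and condition 3.
- One end is in $\{x,y\}\cap B$, and the other is outside $B\cup\{o\}$. Then $k>R$. By condition 2, at least $R/2$ edges of the path have $|\varphi_{e'}|\le\lambda-\varepsilon/2$. So the difference is at most $\lambda k-\varepsilon R/4+2/\varepsilon\le\lambda k$.

Thus $z$ exists.

**Discretisation.** Put $\theta=\eta^2/3$. Partition $X$ into boxes by placing each $\varphi_{e'}$, $e'\in N(e)$, in an interval $[j\theta,(j+1)\theta)$ with $j\in\mathbb Z$. Let $\mathcal C_e$ consist of the boxes containing a good point. Since $\ell\le1/\eta$, their number is bounded in terms of $\Delta$ and $\delta$.

In each such box fix a good point $\varphi^*$ with target $z$, and set $\psi=(1+\theta)(z-\varphi^*)$. Suppose $\varphi_e^*\ge0$; the other case is again symmetric. Every $\varphi$ in the box has $\varphi_e\ge0$ and $\varphi_e+\psi_e\le-1$. Define $\tau(\varphi)$ by $\varphi_e+\tau\psi_e=-1$.

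For $t\le\tau$, the increments of $\varphi+t\psi$ on $e$ and its parallel edges have absolute value at most $\ell$. On $\Gamma$ they have absolute value at most $\theta+\lambda+2\lambda\theta\le\ell$. Hence $W$ increases by at most $|N(e)|/\eta$. Finally, $\|\psi\|\le4\ell\sqrt{|N(e)|}$ and
$$\int_0^\tau U''(\varphi_e+t\psi_e)\,dt=\frac{U'(\varphi_e)-U'(-1)}{|\psi_e|}\ge\frac1{\|\psi\|}.$$
Take $M$ sufficiently large. ∎

### Sliding the boxes

Given $\delta$, let $\Omega$ be a large closed ball centred at $0$ in $X$, and let $m=\mu(\cdot\mid\Omega)$. Let $\Omega'$ be the set of points of $\Omega$ within distance $M$ of its boundary. For all sufficiently large radii,
$$m\le2\mu,\qquad m(\Omega')\le\exp\big(-(|E|+1)/\delta\big)\le\delta.\tag{3}$$
We prove both upper bounds for $m$, uniformly in the radius. They then pass to $\mu$.

Let $f>0$ be smooth on $\Omega$, with $\nu=f^2m$ a probability measure. Define
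$$Q_e(h)=\mathbb E_\nu\big[\|\nabla h\|^2+U''(\varphi_e)h^2\big],\qquad I_e=\sum_{e'\in N(e)}\mathbb E_\nu(\nabla\log f^2)_{e'}^2 .$$

**Lemma 7.** There is $\mathcal G_e\subseteq\Omega$ such that, for every smooth $h$,
$$\nu(\mathcal G_e^c)\le\nu(\mathcal B_e)+\nu(\Omega')+M^4I_e,\qquad \mathbb E_\nu[h^2\mathbf 1_{\mathcal G_e}]\le8M^4Q_e(h).$$

*Proof.* Fix a box in $\mathcal C_e$, and let $A$ be its intersection with $\Omega\setminus\Omega'$. By Lemma 6(iii) and translation invariance of Lebesgue measure, every $F\ge0$ satisfies
$$\int_A\int_0^{\tau(\varphi)}F(\varphi+t\psi)\,dt\,dm(\varphi)\le M\,\mathbb E_mF.\tag{4}$$

Discard from $A$ the points for which $f(\varphi+t\psi)<f(\varphi)/2$ for some $t\le\tau$. At these points,
$$f(\varphi)^2\le4\int_0^\tau(\partial_\psi f)^2(\varphi+t\psi)\,dt .$$
By (4), their $\nu$-measure is at most $M\,\mathbb E_\nu\langle\nabla\log f^2,\psi\rangle^2\le M^3I_e$.

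For each $t\le\tau$,
$$h(\varphi)^2\le2h(\varphi+t\psi)^2+2M^2\int_0^\tau\|\nabla h\|^2(\varphi+s\psi)\,ds .$$
Average over $t$ with weight $U''(\varphi_e+t\psi_e)$, whose total mass is at least $1/M$. At the retained points this gives
$$(h^2f^2)(\varphi)\le8M^2\int_0^\tau F(\varphi+t\psi)\,dt,\qquad F=\big(\|\nabla h\|^2+U''(\varphi_e)h^2\big)f^2 .$$
Apply (4), and let $\mathcal G_e$ be the union of the retained sets over the at most $M$ boxes. ∎

### The Bochner inequality

The following standard computation also underlies the Helffer–Sjöstrand method [10]. Let $\mathcal Lu=\operatorname{div}\nabla u-\langle\nabla W,\nabla u\rangle$. Suppose $u$ is smooth on $\Omega$ with zero normal derivative, and put $w=\nabla u$. Since $\varphi\mapsto(\varphi_e)_e$ is an isometry into $\mathbb R^E$,
$$\tfrac12\mathcal L\|w\|^2=\sum_e\big(\|\nabla w_e\|^2+U''(\varphi_e)w_e^2\big)+\langle w,\nabla\mathcal Lu\rangle .$$
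On $\partial\Omega$, differentiating $\langle w,\varphi\rangle=0$ along $w$ shows that the outward derivative of $\|w\|^2$ is nonpositive. Integrating against $\nu$ therefore gives
$$\sum_eQ_e(w_e)\le-\mathbb E_\nu\Big[\langle w,\nabla\mathcal Lu\rangle+\tfrac12\big\langle\nabla\log f^2,\nabla\|w\|^2\big\rangle\Big].\tag{5}$$

## 4. The upper bound in Theorem 1

We use the KLS theorem [1,3] in the following form. There is a universal $\kappa\ge1$ such that every log-concave probability measure $m$, with largest covariance eigenvalue $\sigma^2$, satisfies
$$\operatorname{Var}_m h\le\kappa\sigma^2\,\mathbb E_m\|\nabla h\|^2 .$$

Take $\delta=1/(48\kappa)$ and $f=1$. By (3) and Lemmas 6 and 7, $m(\mathcal G_e^c)\le3\delta\le1/2$. We have the identity
$$m(\mathcal G_e)\,\mathbb E_mh=\mathbb E_m[h\mathbf 1_{\mathcal G_e}]+\mathbb E_m[(h-\mathbb E_mh)\mathbf 1_{\mathcal G_e^c}].$$
Cauchy–Schwarz, Lemma 7 and KLS now give
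$$(\mathbb E_mh)^2\le(64M^4+24\delta\kappa\sigma^2)Q_e(h)=(64M^4+\sigma^2/2)Q_e(h).$$

Choose a unit vector $\psi$ with $\operatorname{Var}_m\langle\psi,\varphi\rangle=\sigma^2$. Since $m$ is even, the Neumann problem $-\mathcal Lu=\langle\psi,\varphi\rangle$ has a smooth solution. Put $w=\nabla u$. Integration by parts gives $\langle\psi,\mathbb E_mw\rangle=\sigma^2$, so (5) gives $\sum_eQ_e(w_e)\le\sigma^2$. Hence
$$\sigma^4\le\sum_e(\mathbb E_mw_e)^2\le(64M^4+\sigma^2/2)\sigma^2 .$$
Thus $\sigma^2\le128M^4$. ∎

## 5. Proof of Theorem 2

Fix $\delta=\exp(-128)/10$. Let $K$ be the least constant such that $\operatorname{Ent}_m(g^2)\le K\,\mathbb E_m\|\nabla g\|^2$ for all smooth $g$. It is finite because $m$ has a smooth positive density on a closed ball. We bound $K$ in terms of $\Delta,a,b$, and may assume $K\ge1$.

We use three standard facts. Let $\nu=\exp(u)m$ be a probability measure with $u$ smooth, and put $H=\mathbb E_\nu u$. Let $(\varphi,\varphi')$ be a coupling of $\nu$ and $m$ minimising $\mathbb E\|\varphi-\varphi'\|^2$. Then
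$$\mathbb E_\nu F\le H+\log\mathbb E_m\exp F\quad\text{for bounded }F,\tag{6}$$
$$\mathbb E\|\varphi-\varphi'\|^2\le KH,\tag{7}$$
$$H\le\mathbb E\langle\nabla u(\varphi),\varphi-\varphi'\rangle.\tag{8}$$
Inequality (6) is the entropy inequality, valid for any pair of probability measures. Inequality (7) is the Otto–Villani theorem [15]. Inequality (8) is the above-tangent inequality for entropy relative to a log-concave measure [7,15].

**Step 1: an extremal measure.** Following Rothaus [19], maximise
$$\Phi(f)=\operatorname{Ent}_m(f^2)-\tfrac K2\,\mathbb E_m\|\nabla f\|^2\qquad\text{subject to }\mathbb E_mf^2=1 .$$
The supremum $\beta$ is positive by the definition of $K$. The Sobolev inequality bounds the entropy by an arbitrarily small multiple of the energy plus a constant. So a maximising sequence is bounded in $H^1(\Omega)$, and Rellich compactness gives a maximiser $f\ge0$. It solves the Neumann problem
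$$-\tfrac K2\mathcal Lf=(\log f^2-\beta)f.\tag{9}$$
Elliptic regularity gives $f\in C^2(\Omega)$. The strong maximum principle and boundary point lemma hold for the nonlinearity $f\log f$ [21]. Thus $f$ is positive, and hence smooth, on the closed ball.

Put
$$u=\log f^2,\quad\nu=f^2m,\quad w=\nabla u,\quad H=\mathbb E_\nu u,\quad I=\mathbb E_\nu\|w\|^2 .$$
Since $\beta=H-KI/8>0$, we have $H>0$ and $I\le8H/K$.

Equation (9) reads $\mathcal Lu+\frac12\|w\|^2=-\frac4K(u-\beta)$. Substituting in (5),
$$\sum_eQ_e(w_e)\le4I/K\le32H/K^2.\tag{10}$$

If $\mathbb E_\nu g^2=1$, integration by parts and (9) give
$$\mathbb E_m\|\nabla(fg)\|^2=\mathbb E_\nu\|\nabla g\|^2+\tfrac2K\big(\mathbb E_\nu[g^2u]-\beta\big).$$
Also $\operatorname{Ent}_m(f^2g^2)=\operatorname{Ent}_\nu(g^2)+\mathbb E_\nu[g^2u]$. The inequality $\Phi(fg)\le\beta$ therefore says that $\nu$ itself satisfies
$$\operatorname{Ent}_\nu(g^2)\le\tfrac K2\,\mathbb E_\nu\|\nabla g\|^2.\tag{11}$$

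**Step 2: few edges are exceptional.** If $H\ge|E|$, put $S=E$. Otherwise put
$$S=\{e:\nu(\mathcal B_e)>8\delta\}\cup\{e:I_e>\delta/M^4\}.$$
We claim that $|S|\le C_1H$, where $C_1=C_1(\Delta)$. This is clear when $H\geq|E|$.

In the other case, Lemma 6(i) lets us select a fraction at least $1/M$ of the first set with pairwise disjoint neighbourhoods. Call these edges $e_1,\dots,e_k$, and let $F=\sum_i\mathbf 1_{\mathcal B_{e_i}}$. Expand $\exp F$ as a product and use Lemma 6(ii) and (3). This gives $\mathbb E_m\exp F\le(1+4\delta)^k$. By (6), $8\delta k\le H+4\delta k$, so $k\le H/(4\delta)$.

The size of the second set is controlled by $\sum_eI_e\le MI\le8MH$. This proves the claim.

**Step 3: the remaining edges.** Let $e\notin S$, so that $H<|E|$. Apply (6) to $\delta^{-1}(|E|+1)\mathbf 1_{\Omega'}$ and use (3). This gives $\nu(\Omega')\le\delta$. By Lemma 7,
$$\nu(\mathcal G_e^c)\le10\delta=\exp(-128).$$
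The entropy inequality relative to $\nu$ then gives
$$128\,\mathbb E_\nu[h^2\mathbf 1_{\mathcal G_e^c}]\le\operatorname{Ent}_\nu(h^2)+(\log2)\,\mathbb E_\nu h^2 .$$
Combining this with (11) and Lemma 7, we obtain
$$\mathbb E_\nu h^2\le(16M^4+K/128)\,Q_e(h).$$
Take $h=w_e$, sum over $e\notin S$, and use (10):
$$I':=\sum_{e\notin S}\mathbb E_\nu w_e^2\le\Big(\frac{512M^4}K+\frac14\Big)\frac HK.\tag{12}$$

**Step 4: absorption.** Lemma 5(c), (3) and (6) bound the expectation of $\sum_{e\in S}\varphi_e^2$ by $C(H+|S|)$, under both $\nu$ and $m$. By Step 2,
$$\mathbb E\sum_{e\in S}(\varphi_e-\varphi'_e)^2\le C_2H,\qquad C_2=C_2(\Delta,a,b).$$
Split the inner product in (8) over $S$ and its complement. Cauchy–Schwarz and (7) give
$$H\le\sqrt{I\,C_2H}+\sqrt{I'KH}.$$
Insert $I\le8H/K$ and (12), and divide by $H$:
$$1\le\sqrt{\frac{8C_2}K}+\sqrt{\frac{512M^4}K+\frac14}.$$
The right side tends to $1/2$ as $K\to\infty$. Hence $K\le C(\Delta,a,b)$.

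Let the radius of $\Omega$ tend to infinity to obtain the inequality for $\mu$. The tail bound (1) follows by Herbst's argument and the symmetry of $\mu$. ∎

## 6. The lower bound in Theorem 1

We use a Mermin–Wagner argument. The idea of moving nearly saturated clusters rigidly comes from Richthammer [18] and Miłoś–Peled [13].

Return to the pair $(\varphi,r)$ of Section 2, and fix $\psi\in X$. For small $\varepsilon$, let $T=\{e:r_e-|\varphi_e|<\varepsilon\}$. Choose $p_e=p(r_e,\varphi_e)\in[0,1]$, smooth in $\varphi_e$, such that:

- $p_e=1$ when $r_e-|\varphi_e|\le\varepsilon/2$;
- $p_e$ and its derivative vanish when $e\notin T$;
- $|\partial p_e/\partial\varphi_e|\le8/\varepsilon$.

For example, take $1-p(r,t)=\chi(r-t)\chi(r+t)$ for a suitable smooth step function $\chi$.

Call two edges adjacent if they share a non-root vertex. Order the vertices with $o$ first. For $\omega\subseteq E$, define $\psi^\omega\in X$ as follows. On the vertices of each connected cluster of $\omega$, replace $\psi$ by its value at the first vertex of that cluster. Elsewhere leave $\psi$ unchanged. Then $\psi^\omega_e=0$ for $e\in\omega$.

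Given $(\varphi,r)$, include each edge in $\omega$ independently with probability $p_e$, and let $w=\mathbb E[\psi^\omega\mid\varphi,r]$. For fixed $r$, this is a smooth vector field on $P_r$. It satisfies $w_e=0$ near the faces $|\varphi_e|=r_e$. Put
$$\Xi=\sum_{A\subseteq T\text{ connected}}4\Delta|A|^3\sum_{e\in A}\psi_e^2 .$$

Every $\xi\in X$ satisfies $\|\xi\|^2\le2\Delta\sum_v\xi(v)^2$. A connected edge set $A$ has at most $2|A|$ vertices, and the squared oscillation of $\psi$ on them is at most $|A|\sum_{e\in A}\psi_e^2$. Hence $\|w-\psi\|^2\le\Xi$.

Next, $\partial w/\partial p_e$ is the conditional mean of $\psi^{\omega\cup e}-\psi^{\omega\setminus e}$. This difference is supported on the cluster of $e$ in $\omega\cup e$, and is bounded there by the oscillation of $\psi$. Each connected set $A$ can arise for at most $|A|$ choices of $e$. So $\sum_{e\in T}\|\partial w/\partial p_e\|^2\le\Xi$, and the Jacobian satisfies
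$$\|\nabla w\|_{\rm HS}^2\le64\varepsilon^{-2}\Xi .$$

At most $(6\Delta)^k$ connected sets of $k$ edges contain a given edge. By Lemma 5(b), we can fix $\varepsilon=\varepsilon(\Delta)$ so that
$$\mathbb E\Xi\le\|\psi\|^2\sum_{k\ge1}4\Delta k^3(6\Delta q(\varepsilon))^k\le\|\psi\|^2/4 .$$

Both $w$ and $w\operatorname{div}w-(\nabla w)w$ are tangent to the facets of $P_r$. Apply the divergence theorem and then average over $r$. This gives
$$\mathbb E\langle\psi,w\rangle=-\mathbb E[\langle\psi,\varphi\rangle\operatorname{div}w],$$
$$\mathbb E(\operatorname{div}w)^2=\mathbb E\operatorname{tr}\big((\nabla w)^2\big)\le16\varepsilon^{-2}\|\psi\|^2 .$$
Since $\mathbb E\|w-\psi\|^2\le\|\psi\|^2/4$, we also have $\mathbb E\langle\psi,w\rangle\ge\|\psi\|^2/2$. Cauchy–Schwarz yields $\operatorname{Var}\langle\psi,\varphi\rangle\ge\varepsilon^2\|\psi\|^2/64$. ∎

## 7. Proofs of the corollaries

Corollary 3 follows from $\operatorname{Var}\varphi(v)\asymp R_{\rm eff}(v,o)$ and the standard resistance estimates. For the hammock potential, the upper bound also follows from (1).

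**Upper bound in Corollary 4(a).** If $|\varphi(v)|\ge t$, the average of $\varphi$ over the graph ball of radius $t/2$ about $v$ in $\mathbb Z^d$ has absolute value at least $t/2$. Since $\mathsf G(x,y)\le C_d(1+|x-y|)^{2-d}$, this average is a functional of squared norm at most $C_dt^{2-d}$. Inequality (1) gives the stated tail, and a union bound controls the maximum.

**Upper bound in Corollary 4(b).** Let $\bar\varphi$ be the average of $\varphi$ over $V$. By the spectral gap, the average of $\varphi-\bar\varphi$ over a set $B$ is a functional of squared norm at most $1/(\gamma|B|)$. The Lipschitz property and (1) give
$$\mathbb P(|\varphi(v)-\bar\varphi|\ge t+1)\le2\exp(-c_\Delta\gamma|B(v,t)|).$$
The spectral gap also gives $|B(v,t)|\ge\min\{n/2,(1+\gamma/(2\Delta))^t\}$ for integers $t\ge0$. Take $t=\lceil C\log\log n\rceil$ and use a union bound.

**Lower bounds.** We adapt the disjoint-ball argument of Benjamini, Yadin and Yehudayoff [2]. Suppose there are $N$ disjoint balls $B(v_i,k)$ avoiding the root, each with at most $s$ vertices. Condition on the heights outside the balls $B(v_i,k-1)$. The $N$ fillings are then independent, each uniform on a convex set $P_i$ of dimension at most $s$.

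Let $a_i$ be the least height on the sphere of radius $k$ about $v_i$. Every filling has height at least $a_i-k$ at $v_i$. The filling
$$z(x)=\min_{y:\operatorname{dist}(y,v_i)=k}\big(\varphi(y)+\operatorname{dist}(x,y)\big)$$
has height $a_i+k$ there. The set $\frac34z+\frac14P_i\subseteq P_i$ has relative volume at least $4^{-s}$, and on it $\varphi(v_i)\ge a_i+k/2$. Therefore
$$\mathbb P(\max\varphi-\min\varphi<k/2)\le(1-4^{-s})^N .$$

In (a), take $k=\lfloor c(\log L)^{1/d}\rfloor$, with $s\le(2k+1)^d$ and $N\ge c_d(L/k)^d$. In (b), take $k=\lfloor c\log\log n\rfloor$, with $s\le\Delta^{k+1}$ and $N\ge n\Delta^{-2k-1}-1$. For sufficiently small $c$, we have $N4^{-s}\to\infty$ in both cases. ∎
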